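\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\fix}{\mathrm{Fix}\,}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\F}{\mathbf F}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[The minimum number of fixed points on surfaces]{The minimum number of fixed points\\ of a surface selfmap is computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55M20, 57K20, 20E05, 20F10}
\keywords{Minimum number of fixed points, index, surface selfmap, free group, algorithm}

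\begin{abstract}
Surfaces of negative Euler characteristic are the only compact manifolds on which the Nielsen number can be smaller than the minimum number of fixed points in a homotopy class. We give an algorithm that computes this minimum for every selfmap of every such surface, closed or not, orientable or not. In particular, it is decidable whether a surface selfmap can be deformed to have no fixed points.

For closed surfaces, we show that the minimum for a map that is not a homotopy equivalence equals the minimum for an explicit selfmap of the once-holed surface. For surfaces with boundary, we encode a minimal map by boundedly many words in a free group, and we show that these words can be shortened to a computable length.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a selfmap of a compact connected polyhedron. The original problem of Nielsen fixed point theory is to determine
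$$\MF[f]:=\min\{\#\fix g\mid g\simeq f\},$$
the \emph{minimum number} of fixed points in the homotopy class of $f$ (see \cite{J83} for background). The theory divides $\fix f$ into fixed point classes $\F$ and gives each an index $\ind(f,\F)$. The \emph{Nielsen number} $N(f)$ counts the classes of nonzero index. One always has $N(f)\leq\MF[f]$. Equality holds if the polyhedron has no local cut point and is not a surface of negative Euler characteristic \cite{J80}.

On graphs and surfaces, the indices are well understood. Jiang, Wang and Zhang \cite{JWZ} bounded them in terms of the rank $\rk(f,\F)$ of a fixed subgroup. For $\pi_1$-injective graph maps, Zhang and Zhao \cite{ZZ1} introduced the number $a(f,\F)$ of classes of attracting fixed words. They conjectured, and then proved \cite{ZZ2}, that
$$\ind(f,\F)=1-\rk(f,\F)-a(f,\F).$$
For surface homeomorphisms, the indices settle the minimum problem.

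\begin{thm}[Jiang--Guo, \cite{JG}]\label{thm:JG}
If $f$ is a homeomorphism of a compact surface, then $\MF[f]=N(f)$.
\end{thm}

For general surface maps they do not. Jiang \cite{J84,J85} found, on every surface of negative Euler characteristic, a map with $N(f)=0<\MF[f]$. He also expressed $\MF[f]$ through equations in braid groups \cite{J89}. A search for solutions confirms any true upper bound for $\MF[f]$, but it gives no way to confirm a lower bound. Kelly \cite{K} determined $\MF[f]$ for the pair of pants, and index bounds for minimal maps are known in general \cite{GK}. We know of no published algorithm for general surfaces, nor of one that treats all selfmaps of a single closed hyperbolic surface.

Our main result solves the minimum problem algorithmically.

\begin{thm}\label{thm:main}
There is an algorithm which, given a compact connected surface $S$ with $\chi(S)<0$ and the endomorphism of $\pi_1(S)$ induced by a selfmap $f$, computes $\MF[f]$.
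\end{thm}

The surface may be closed or nonorientable, and the endomorphism is arbitrary.

\begin{cor}
It is decidable whether a selfmap of such a surface is homotopic to a map without fixed points.
\end{cor}

The closed case rests on the following reduction.

\begin{thm}\label{thm:closed}
Let $S$ be closed with $\chi(S)<0$, and suppose that $f:S\to S$ is not a homotopy equivalence. One can construct an open disc $D\subset S$ and a map $f'\simeq f$ with image in $S_0=S\setminus D$ such that
$$\MF[f]=\MF[f'|_{S_0}:S_0\to S_0].$$
In particular, $\MF[f]$ is attained by a map that is not surjective.
\end{thm}

When $S$ has boundary, we cut it into discs along arcs and study the preimages of these arcs, as Kelly did in \cite{K}. We call the resulting curve system a \emph{picture}. It has a computable \emph{cost}, which counts the essential pieces in a subdivision of the fixed point classes (Definition \ref{def:cost}).

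\begin{thm}\label{thm:bounded}
Suppose that $\chi(S)<0$ and $\partial S\neq\emptyset$. From $f$ one can compute a number $N$ such that $\MF[f]$ is the least cost of a picture whose faces are discs and which has at most $N$ crossings.
\end{thm}

\begin{rem}
Throughout, \emph{bounded} means bounded by a computable function of the input data. The resulting $N$ is enormous, and we make no claim of efficiency.
\end{rem}

Section \ref{sec:words} proves a shortening theorem for words, independent of surfaces. Section \ref{sec:pictures} introduces pictures and identifies $\MF[f]$ with their least cost. Section \ref{sec:tight} describes an optimal picture by words. The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:examples} contains two examples.

\section{Words in free groups}\label{sec:words}

\subsection{Systems of words}

Let $\Gamma$ be a finite connected simplicial graph with universal cover $T$. Let $\phi:\Gamma\to\Gamma$ send vertices to vertices and edges to edge paths. A \emph{word} is a reduced edge path, and a \emph{factor} is a subpath. We write $\bar x$ for the inverse and $[x]$ for the reduction of a path $x$. A \emph{copy} of $x$ is an occurrence of $x$ or $\bar x$. A word is \emph{primitive} if it is nontrivial, closed, cyclically reduced and not a proper power.

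Let $\Gamma_j\to\Gamma$ be the Stallings graph of the image of $\phi^j$ on $\pi_1$, with $\Gamma_0=\Gamma$. A word is \emph{carried} by $\Gamma_j$ if it lifts to $\Gamma_j$. The ranks of these graphs do not increase, so $\Gamma_n$ and $\Gamma_{n+1}$ have equal rank for some $n\leq\rk\,\pi_1(\Gamma)$. Since free groups of finite rank are Hopfian, $\phi$ is injective on $\pi_1(\Gamma_n)$ (compare \cite{IT}). It therefore embeds the universal cover of $\Gamma_n$ quasi-isometrically in $T$, with computable constants. Fix an immersion $\Theta\to\Gamma$ of a finite graph that has $\Gamma$ and $\Gamma_n$ among its components.

A \emph{system} $W$ is a finite tuple of words, each with a chosen lift to $\Theta$. It defines a finite structure $M(W)$ whose elements are the \emph{positions} in the words, $|x|+1$ of them for each word $x$. The relations are:
\begin{itemize}
\item membership in each word, and the order within a word;
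\item the labels in $\Theta$ of a position and of the edge following it;
\item $\Eq^+(i,j,i',j')$ and $\Eq^-(i,j,i',j')$, saying that the factor from $i$ to $j$ is equal, respectively inverse, to the factor from $i'$ to $j'$ as a path in $\Gamma$.
\end{itemize}
Concatenation, reduced products, commutation and primitivity are first-order definable. One sentence characterizes the structures $M(W)$ among finite structures, because $\Eq^{\pm}$ are determined by a letter-by-letter recursion. Two systems are \emph{$q$-equivalent} if they satisfy the same sentences of quantifier depth at most $q$.

Following Kempa and Prezza \cite{KP}, an \emph{attractor} of $W$ is a set of positions, called \emph{marks}, such that every factor has a copy in $W$ containing a mark.

\begin{defn}
A \emph{$\phi$-table} in $W$ is a list of pairs $(x,x')$ of members of $W$ with $x'=[\phi(x)]$, in which each first entry $x$ is
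\begin{enumerate}
\item a word of length at most one, or a word whose chosen lift lies in $\Gamma_n$; or
\item a concatenation, without cancellation, of two earlier first entries; or
\item a positive power of an earlier first entry that is primitive.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:words}
Let $W$ have at most $B$ words, an attractor of size at most $B$, and a $\phi$-table. For every $q$ there is a $q$-equivalent system in which the corresponding pairs form a $\phi$-table, and whose total length is bounded in terms of $\Gamma,\phi,\Theta,B,q$.
\end{thm}

We begin with a normalization. Consider a pair of kind (3) with $x=y^j$ and $[\phi(y)]$ nontrivial. Write $[\phi(y)]=pz^d\bar p$ with $z$ primitive, and add $z,z^d,z^{dj}$ to $W$. Mark the ends of all words. After increasing $B$ and $q$, every hypothesis is expressed by a sentence of depth $q$, except the following two.
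\begin{itemize}
\item[(L1)] $x'=[\phi(x)]$ whenever the lift of $x$ lies in $\Gamma_n$. We call these the \emph{carried pairs}.
\item[(L2)] For each pair of kind (3) as above, the exponent of $z^{dj}$ is the product of the exponents of $z^d$ and $y^j$.
\end{itemize}
By induction along the list, any $q$-equivalent system satisfying (L1) and (L2) has the required $\phi$-table. From now on, $W$ is a shortest such system, and $M=M(W)$.

\subsection{Bounding the exponents}

A \emph{period} is a primitive word up to cyclic permutation and inversion. A \emph{$z$-repetition} is an occurrence in $W$, of length at least $3|z|$, of a factor of a power of $z$ or $\bar z$, which cannot be extended as such. Its \emph{exponent} is its length divided by $|z|$. Its \emph{type} is the word it spells, up to inversion. By the Fine--Wilf lemma,
\begin{equation}\label{eq:FW}
\text{distinct repetitions with periods $z_1,z_2$ share fewer than $|z_1|+|z_2|$ letters.}
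\end{equation}
If $[\phi(z)]$ is nontrivial, it is conjugate to the $d(z)$-th power of a period $z^+$, with $d(z)\geq1$.

The next lemma is modelled on Bulitko's bound for the exponent of periodicity in word equations \cite{Bu}. The additional difficulty is the product in (L2).

\begin{lem}\label{lem:exponent}
The exponents of the repetitions in $W$ are bounded.
\end{lem}

\begin{proof}
\step{Step 1: two observations.}
First, for each $z$ there are boundedly many types of $z$-repetitions. Indeed, a repetition either contains an end of its word, or has a copy which, together with its two adjacent letters, contains a mark. By \eqref{eq:FW}, boundedly many $z$-repetitions come within distance one of a given mark.

Second, there is a bounded $c$ with the following property. In a carried pair $(x,x')$, every repetition of exponent at least $c$ in one word \emph{corresponds} to a repetition in the other. If the one in $x$ has period $z$ and exponent $s$, then the one in $x'$ has period $z^+$ and exponent $s'$, where
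\begin{equation}\label{eq:corr}
d(z)\leq c,\qquad |z|/c\leq|z^+|\leq c|z|,\qquad |s'-d(z)s|\leq c.
\end{equation}
To see this, regard a repetition as the overlap of a geodesic with an axis. Our equivariant quasi-isometric embedding matches such overlaps up to bounded error. It remains to see that the axes belong to the relevant subgroups. Apart from bounded end segments, $x$ and $x'$ lift to finite graphs immersed in $\Gamma$. Along a long repetition, a bounded power of the period closes up in that graph, as required.

\step{Step 2: large repetitions.}
Join $z$ to $z^+$ if they are the periods of corresponding repetitions, one of which has exponent at least $E_*$. For a suitable bounded $E_*$, each component of this graph has at most $2B$ vertices. Otherwise, take a connected set of $2B+1$ periods. Their lengths differ by factors of at most $c^{2B}$. Each has a repetition of exponent at least $E_*/c-c$, and at least half of some copy of this lies on one side of a mark. Two periods use the same side of the same mark, contradicting \eqref{eq:FW}.

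Take a period whose repetition has the largest exponent in $W$, together with the periods occurring in (L2). Let $\mathcal Z$ be the union of their components. The repetitions with periods in $\mathcal Z$ have boundedly many types. Step 5 will specify a rapidly growing computable function $E_0\mapsto E_1$. By the pigeonhole principle, there is a bounded $E_0\geq E_*$ such that none of these repetitions has exponent in $(E_0,E_1]$. Call those with exponent greater than $E_1$ \emph{large}. In each carried pair, large repetitions correspond bijectively.

We shall shorten $W$ if a large repetition exists, which proves the lemma. In Steps 3--5, bounds may depend on $E_0$ but not on $E_1$.

\step{Step 3: coordinates.}
Choose a representative word for each $z\in\mathcal Z$. The \emph{core} of a large $z$-repetition is the union of the copies of this word lying at distance at least $3|z|$ from both ends. Regard copies and cores as half-open intervals of positions. A core of type $r$ consists of $e_r$ copies. Let $e=(e_r)$, and let $e^z$ be the part of $e$ belonging to $z$.

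If two cores meet, then by \eqref{eq:FW} the repetition with the shorter period lies inside the other, and its core is shorter than the longer period. So we may choose the representatives, in order of increasing length, such that their endpoints are not interior to cores with shorter periods. Then any two cores are disjoint, or one lies in a single period of the other.

If a position $i$ lies in a $z$-core, let $n_z(i)\geq0$ be the number of whole periods preceding it in that core, and let $\rho_z(i)$ be its translate in the first period. Otherwise put $n_z(i)=0$ and $\rho_z(i)=i$. Applying all the $\rho_z$, longest period first, sends $i$ to a position $\sigma(i)$. The coordinates $n_z$ identify each fibre of $\sigma$ with a product of intervals $\{0,\dots,e_r-1\}$.

\step{Step 4: definability.}
Fix $z\in\mathcal Z$. We claim that $i\mapsto(\rho_z(i),n_z(i))$ interprets $M$ in the disjoint union of $M$ and $(\Z,+,<,e^z)$, by formulas of bounded size. We allow an occurrence of $z$ and of each large type as parameters in $M$.

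In $M$ we can define the $z$-repetitions, their cores, and translation by $|z|$ inside them. Hence the image of the interpretation and the order are definable. So are the labels, since the lift of a repetition to $\Theta$ is periodic with period a bounded multiple of $|z|$.

For $\Eq^+$, \emph{trim} a factor as follows. Delete its first $|z|$ letters for as long as it begins with $3|z|$ letters of a $z$-repetition, and then do the same at the other end. Two factors are equal exactly when they lose equally many periods at each end and their trimmed forms are equal. For the factor from $i$ to $j$, each number of deleted periods is one of boundedly many affine expressions in $n_z(i),n_z(j),e^z$, and the cases are definable. An end that has been trimmed lies within three periods of the end of a repetition, unless the whole factor has shrunk to less than three periods. In each case a copy of the trimmed factor is definable from $\rho_z(i)$ and $\rho_z(j)$. The same argument applies to $\Eq^-$. This proves the claim.

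Now compose these interpretations. By the Feferman--Vaught theorem \cite{FV}, a formula on a disjoint union is effectively a Boolean combination of formulas on the summands. So for fixed values of $\sigma$, each relation of $M$ is a Boolean combination of Presburger formulas of bounded size. Each of these involves only $e^z$ and $z$-coordinates, for a single $z$.

Use these same formulas with another positive vector $\varepsilon$ in place of $e$, taking the evident formulas for the order and for the letters in $\Gamma$. This defines a finite structure $M_\varepsilon$. A quantifier over $M_\varepsilon$ is a finite disjunction or conjunction over the values of $\sigma$, followed by boundedly many integer quantifiers. Disjunctions and conjunctions do not increase depth. Hence for each $q'$ there is a bounded $Q$ with the following property:
\begin{equation}\label{eq:transfer}
\begin{gathered}
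\text{if $\varepsilon^z$ and $e^z$ satisfy the same Presburger formulas of depth $Q$ for all $z$,}\\
\text{then $M_\varepsilon$ and $M$ are $q'$-equivalent.}
\end{gathered}
\end{equation}
This remains true if boundedly many positions with bounded coordinates are named. We take $q'\geq q$ large in terms of $E_0$. Then $M_\varepsilon=M(W_\varepsilon)$, where $W_\varepsilon$ is obtained by giving every core of type $r$ exactly $\varepsilon_r$ periods.

\step{Step 5: arithmetic.}
We impose the following conditions on $\varepsilon$. All of them hold for $e$ and have bounded size.
\begin{itemize}
\item[(A)] $\varepsilon_r\geq E_0$, and for each $z$ a conjunction of linear inequalities and congruences in $\varepsilon^z$ that implies the hypothesis of \eqref{eq:transfer}. This exists by quantifier elimination.
\item[(B)] $\varepsilon_{r'}-d(z)\varepsilon_r=e_{r'}-d(z)e_r$ whenever a large $z$-repetition of type $r$ corresponds to one of type $r'$.
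\item[(C)] The equations (L2). Here each exponent is written as $\varepsilon_r$ plus a constant if the word is a large repetition, and as a constant otherwise.
\end{itemize}
Each equation in (B) or (C) has the form $\lambda^+=\mu\lambda$. Here $\lambda$ is affine in $\varepsilon^z$, the expressions $\lambda^+$ and $\mu$ are affine in $\varepsilon^{z^+}$, and $\mu$ takes the value $d(z)$ at $e$. For each $z$ occurring in this way, draw an arrow $z\to z^+$, select one such $\mu=:\mu_z$, and require the others to equal it.

If $z$ lies on a cycle of $s$ arrows, then $\phi^s(z)$ is conjugate to a nonzero power of $z$ whose exponent is divisible by $d(z)$. So $d(z)$ is bounded. In that case we require $\mu_z=d(z)$, which makes the equations linear, and we erase the arrow. The remaining arrows form a forest. Put $D_z=1$ if no arrow leaves $z$, and $D_z=\mu_zD_{z^+}$ otherwise.

Take $D_z>0$ and $\eta^z=D_z\varepsilon^z$ as new unknowns, with the condition that $D_z$ divides each entry of $\eta^z$. The definition of $D_z$ is linear in these unknowns. So is $D_{z^+}\lambda^+=D_z\lambda$. Multiplying each remaining condition by the appropriate $D_z$ gives linear conditions and divisibility relations between linear forms.

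Bel'tyukov \cite{Be} and Lipshitz \cite{L} proved that solvability of such systems in the integers is decidable. There are finitely many systems of any given size, so every solvable one has a solution below a computable bound. We choose $E_1$ so large that this solution satisfies $\varepsilon_r<e_r$ for every $r$.

\step{Step 6: the shorter system.}
Put $t_r=e_r-\varepsilon_r$. In $W_\varepsilon$, an exponent occurring in (L2) has dropped by $t_r$ if it was large, and is unchanged otherwise. This follows from \eqref{eq:transfer}, with the ends of the core and of its first period named. So (C) gives (L2).

Let $(x,x')$ be a carried pair. Deleting $t_r$ periods from a large $z$-repetition in $x$ multiplies $x$ by a conjugate of $z^{\mp t_r}$. It therefore deletes $d(z)t_r$ periods from the corresponding repetition in $x'$, and $d(z)t_r=t_{r'}$ by (B). The correspondence is determined by bounded neighbourhoods, so the remaining repetitions of shorter period still correspond, with the same pairs of types.

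Perform these deletions in $x$, longest period first. If one large repetition lies in the core of another, their periods differ in length by a factor greater than $E_1/2>c^2$. So by \eqref{eq:corr}, outer repetitions are treated before inner ones in $x'$ too. We arrive at the corresponding pair of $W_\varepsilon$, which therefore satisfies (L1). This contradicts the minimality of $W$.
\end{proof}

\subsection{Bounding the lengths}

We address positions through copies near the marks, as is done for compressed texts in \cite{NP}. We then apply the standard method of automatic structures \cite{KN}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:words}}]
For a carried pair, lift to $T$ so that $x'$ joins the images of the ends of $x$. Let $o(i)$ be the position of $x'$ nearest to the image of a position $i$ of $x$. Let $b(i)$ be the bounded word from $o(i)$ to that image. Add to $M$ the relations $O_b(i,i')$, meaning $o(i)=i'$ and $b(i)=b$.

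Now (L1) follows from a sentence: the ends match, and for each edge $a$ of $x$ from $i$ to $i+1$, the path $b(i)\phi(a)\overline{b(i+1)}$ reduces to the segment of $x'$ from $o(i)$ to $o(i+1)$. By Lemma \ref{lem:exponent}, (L2) also follows from a sentence of bounded size that is true in $M$. Let $\Psi$ be the conjunction of these with the axiom for systems and a sentence specifying the $q$-equivalence class. It suffices to find a model of $\Psi$ of bounded size.

Put $L_t=4^t$. Let $\mathcal A_t$ consist of the factors whose two ends lie at distances in $\{0,L_t,\dots,6L_t\}$ from one mark, the words of $W$ of length at most $4L_t$, and their inverses. This set has bounded size. A \emph{$t$-window} is an occurrence of a member of $\mathcal A_t$. Its \emph{shape} is that member, together with a record of which of its ends are ends of the ambient word. It \emph{fits} a position $i$ if it contains the $L_t$-neighbourhood of $i$ in that word.

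Every $i$ has a fitting $t$-window inside its $L_{t+1}$-neighbourhood. This is clear within distance $3L_t$ of an end. Elsewhere, the $3L_t$-neighbourhood of $i$ has a copy through a mark, and we pull back a window from that copy.

An \emph{address} of $i$ is a nested sequence of fitting windows, one for each level $t$, starting from a whole word and followed by $i$ itself. By Lemma \ref{lem:exponent}, two occurrences of a word of length $L$ are at least a fixed fraction of $L$ apart. Each step in an address is therefore specified by one of boundedly many digits.

Fix a relation of $M$, possibly equality. Fix the addresses of its arguments down to level $t$, ending in windows $\omega_1,\omega_2,\dots$. We claim that there are boundedly many possibilities for the \emph{residual relation} on the remaining digits. This is clear for bounded $t$, so let $t$ be large.

Call a relative position of two shapes an \emph{alignment} if it matches a common factor of length $L_t$, or matches two recorded ends. By Lemma \ref{lem:exponent}, there are boundedly many alignments. If positions fitted by two windows can be within $L_t$ of each other, then the actual relative position of these windows is an alignment. This proves the claim for order and equality. Labels are determined by the shape and by the lift of one vertex.

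Consider $\Eq^+(i,j,i',j')$. Its solutions with $j-i\leq L_t$ are determined by the shapes and by the actual alignments of $\omega_1$ with $\omega_2$ and of $\omega_3$ with $\omega_4$. A longer solution gives an alignment of $\omega_1$ with $\omega_3$, together with a maximal interval of agreement of length at least $L_t$. It gives the same data for $\omega_2$ and $\omega_4$. There are boundedly many such data. For each choice we record whether the two intervals extend to a single interval of agreement in $W$. These records determine the residual relation. The relation $\Eq^-$ is treated in the same way.

Finally, if $O_b$ has a solution, then $[\phi(\omega_1)]$ and $\omega_2$ share a recorded end or a factor of length at least a fixed fraction of $L_t$. They therefore have one of boundedly many relative positions, and this position and the shapes determine $O_b$. The claim follows.

Number the residual relations at each level. The effect of reading a tuple of digits is then given by one of boundedly many tables. So $M$ is described by a string of tables, and each relation is recognized by a fixed automaton that reads this string and the addresses in parallel. Any string of tables defines a finite structure in the same way. Automata are effectively closed under Boolean operations and projection. Hence a computable automaton recognizes the strings for which the relation standing for equality is a congruence and the quotient satisfies $\Psi$. It accepts the string of $M$, so it accepts a string of bounded length. That string gives the required model.
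\end{proof}

\section{Pictures and their cost}\label{sec:pictures}

In this section and the next, $\chi(S)<0$ and $\partial S\neq\emptyset$.

\subsection{Pictures}

Give $S$ a hyperbolic metric with geodesic boundary. Choose disjoint proper geodesic arcs $\alpha_e$ that cut $S$ into convex discs $D_v$, so that the dual graph $\Gamma$ is simplicial. Parallel arcs are allowed. Write $\alpha=\bigcup\alpha_e$, and let $\kappa:S\to\Gamma$ be the collapsing homotopy equivalence. Choose $\phi:\Gamma\to\Gamma$ and a homotopy $\kappa f\simeq\phi\kappa$. We may assume that $f$ is an explicit piecewise linear map into $\operatorname{int}S$, in general position with respect to $\alpha$.

A pair $(f_1,f_2)$ of selfmaps is \emph{admissible} if
$$f_1|_{\partial S}=\mathrm{id},\qquad f_2(S)\subset\operatorname{int}S,\qquad f_2\simeq ff_1\ \text{ rel }\partial S.$$
The map $f_1$ is then surjective on $\pi_1$. Indeed, its lift to the cover belonging to its image embeds $\partial S$ as a boundary modulo $2$, which forces that cover to have degree one. So $f_1$ is a homotopy equivalence, and by the Dehn--Nielsen theorem it is homotopic rel $\partial S$ to a homeomorphism. In particular it transports local orientations, and the coincidence index of $(f_1,f_2)$ is integer valued.

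For a pair in general position, the \emph{$\alpha$-curves} $f_1^{-1}(\alpha)$ and the \emph{$\beta$-curves} $f_2^{-1}(\alpha)$ are two transverse families of arcs and circles. Each curve is labelled by an edge of $\Gamma$. Each \emph{region}, meaning a complementary component of one family, is labelled by a vertex. This labelled configuration is a \emph{picture}, and the pair \emph{realizes} it. Any two realizations are homotopic through realizations.

The components of the complement of both families are the \emph{faces}. Each has two vertex labels, and it is a \emph{cell} if these agree. A crossing is \emph{diagonal} if its two edge labels agree. In that case two opposite quadrants at the crossing lie in cells.

\begin{defn}\label{def:cost}
A \emph{cluster} is a component of the union of the cells and diagonal crossings. Its \emph{index} is the coincidence index of a realization on it. The \emph{cost} of a picture is the number of clusters of nonzero index.
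\end{defn}

Every coincidence lies in a cluster, and distinct clusters have disjoint closures. So the index is well defined.

A \emph{fold} is a side of a face that joins two crossings with equal labels on the transverse curves. A \emph{lens} is a two-sided face, not a cell, whose corners are diagonal crossings. We distinguish two kinds of interior faces as \emph{regular}. The first is a four-sided face without folds. The second, called a \emph{hexagon}, is a cell with consecutive sides
$$\alpha_{e'},\ \beta_{e'},\ \alpha_{e'},\ \beta_e,\ \alpha_e,\ \beta_e\qquad(e\neq e'),$$
whose second and fifth sides belong to lenses. Here the subscripts give the labels.

\begin{lem}\label{lem:weight}
If all faces are discs, the index of a cluster is the sum of computable \emph{weights} of its cells. The weight of an interior cell depends only on its oriented cyclic sequence of labelled sides. That of a boundary cell depends also on its intersection with $\partial S$. Hexagons have weight zero, and so do regular four-sided cells with two diagonal corners.
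\end{lem}

\begin{proof}
At each diagonal crossing, choose the order of the two image points on $\alpha_e$, keeping them distinct. All coincidences then lie in cells. On a cell labelled $v$, oriented by means of $D_v$, the index is the winding number of $f_1-f_2$ in a convex model of $D_v$. It depends only on the stated data and on the orders chosen at the corners. Define the weight to be its average over all choices.

Reversing one order changes the winding number by $\pm1$, independently of the other orders. So the weight is also the average over any two opposite choices. For the two kinds of cells in the last assertion, only two labels $e,e'$ occur. We can map the cell by $f_1$ and $f_2$ into two disjoint bands joining $\alpha_e$ to $\alpha_{e'}$. Exchanging the bands gives the opposite choice. Both winding numbers vanish.
\end{proof}

\subsection{Changing a picture}

\begin{lem}\label{lem:move}
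Suppose that realizations of pictures $P$ and $P'$ are joined by a homotopy compactly supported in an open set $O\subset\operatorname{int}S$. Suppose that, within $O$, all its coincidences and all clusters of both pictures lie in disjoint open sets $O_j$. If each $O_j$ meets at most one cluster of $P'$, then the cost of $P'$ is at most that of $P$.
\end{lem}

\begin{proof}
Assign a cluster of $P$ to a cluster of $P'$ if they meet outside $O$ or meet the same $O_j$. By connectedness, each cluster of $P$ is assigned at most once. By homotopy invariance, the index of a cluster of $P'$ is the sum of the indices of the clusters assigned to it.
\end{proof}

For example, take two sides of a face that belong to the same family and have the same label, and surger them along an arc in the face. If the face is not a cell, this does not increase the cost: apply the lemma to a neighbourhood of the arc.

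Call a picture \emph{tight} if it minimizes, in lexicographic order,
$$(\text{cost},\ \#\text{crossings},\ -\#\text{lenses},\ \#\text{curves}).$$
A \emph{peak} is a region disjoint from $\partial S$ whose boundary curves all have the same label.

\begin{prop}\label{prop:tight}
A tight picture has the following properties.
\begin{enumerate}
\item Every face is a disc, and there is no peak.
\item It has a realization in which $f_1$ is a homeomorphism.
\item Every fold is a side of a lens, and no two lenses share a corner.
\item The faces that are neither regular nor lenses, called \emph{exceptional}, have boundedly many sides in total.
\item There is no closed chain of hexagons joined through lenses.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A simple closed curve in a face bounds a disc in $S$, because $f_1$ is injective on $\pi_1$. Erasing the picture in that disc does not increase the cost, by Lemma \ref{lem:move}. So faces are discs, and every closed curve of the picture has a crossing.

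Let $R$ be a peak, say for the $\beta$-curves, with label $v$ and boundary label $e=vv'$. Let $U$ be $D_v\cup D_{v'}$ with all arcs except $\alpha_e$ removed. Erase $\partial R$ by a homotopy of $f_2$ within $U$, supported in a neighbourhood $O$ of $\bar R$. Let the $O_j$ be the components of $O\cap f_1^{-1}(U)$. The faces in $O_j$ now have labels $(v,v')$ or $(v',v')$. Surgeries of $\alpha$-curves across the former join all the latter into one, and they create no crossing. Lemma \ref{lem:move} applies, and the number of crossings has dropped, a contradiction. The other family is treated symmetrically.

(2) A closed $\alpha$-curve is null-homotopic, and an innermost one would bound a peak. So the $\alpha$-curves are arcs with the same endpoints and labels as the $\alpha_e$. Their regions are discs, glued in the same pattern as the $D_v$.

(3) Suppose that the ends of a fold are not diagonal. Cancel them by surgery on the transverse curves along the fold. The two edge labels have at most one common vertex, so at most one cell of the new picture meets a neighbourhood of the fold. This contradicts tightness, by Lemma \ref{lem:move}.

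If the ends are diagonal, the fold separates a cell from a face that is not a cell. Unless that face is a lens, surgery in it parallel to the fold creates a lens and destroys none. This again contradicts tightness.

Two lenses cannot share both corners, by (2). If they share one corner, a disc around them contains two arcs crossing three times. Replace these by arcs crossing once. Only one cluster then meets the disc, and we have a contradiction as before.

(4) Let $n_Q$ be the number of corners of a face $Q$, and $j_Q$ its number of folds. Euler's formula gives $\sum(4-n_Q)=4\chi(S)$. Distribute the contribution $2$ of each lens equally between its two adjacent cells. Then
$$\sum_{Q\text{ not a lens}}(4-n_Q+j_Q)=4\chi(S).$$
By (3), the folds of such a face $Q$ are not adjacent, so $j_Q\leq n_Q/2$.

Let $Q$ be interior. The sides of one family that are not folds record the changes of label in the other family. Their number cannot be one. It cannot be zero either, since then all labels would agree and all sides would be folds. So $n_Q-j_Q\geq4$. If equality holds, the four sides that are not folds occur in the cyclic order $\alpha\beta\alpha\beta$ or $\alpha\alpha\beta\beta$. These are the two kinds of regular faces. As boundedly many faces meet $\partial S$, assertion (4) follows.

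(5) Such a chain is a whole cluster. Pull apart the curves at all its lenses. Each hexagon becomes an isolated cell with sides $\alpha_{e'}$ and $\beta_e$, where $e\neq e'$, and this has index zero. The other clusters are unchanged, and the number of crossings drops.
\end{proof}

\begin{prop}\label{prop:cost}
The least cost of a picture is $\MF[f]$. Moreover, suppose that $f_1|_{\partial S}=\mathrm{id}$, that $f_2(S)\subset\operatorname{int}S$, and that $f_2$ is freely homotopic to $ff_1$. Then $f_1$ and $f_2$ have at least $\MF[f]$ coincidences.
\end{prop}

\begin{proof}
Let such a pair have $k$ coincidences. Attach a collar on which $f_1$ stays in $\partial S$ and $f_2$ performs its boundary homotopy in $\operatorname{int}S$. This makes the pair admissible without new coincidences. Move the images of the coincidences off $\alpha$ by an ambient isotopy, and perturb to general position away from them. The resulting picture has cost at most $k$. Any map homotopic to $f$ can be given image in the interior by attaching a collar, without changing its fixed points. So the least cost is at most $\MF[f]$.

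For the reverse inequality, take a tight picture. By Proposition \ref{prop:tight}(2), we may assume that it is realized by $(\mathrm{id},g)$ with $g\simeq f$. Choose disjoint small connected subsurfaces around the clusters. In one of these, $K$, the points $x$ and $g(x)$ lie in a small convex neighbourhood of the same $D_v$. So $g(x)=\exp_x\xi(x)$ for a continuous vector field $\xi$, which does not vanish on $\partial K$.

Keep $\xi$ near $\partial K$, and extend it over $K$ with one zero, or with none if the index of the cluster vanishes. Shorten it by a positive factor that equals one on $\partial K$ and is very small outside a thin collar. Its exponential is homotopic to $g$ rel $\partial K$ and has only that zero as a fixed point. So $\MF[f]$ is at most the least cost, and both assertions follow.
\end{proof}

\section{Tight pictures}\label{sec:tight}

Fix a tight picture. We may assume that its $\alpha$-curves are the arcs $\alpha_e$. We use the notation of Section \ref{sec:words}, with $\Theta$ the disjoint union of $\Gamma$, $\Gamma_n$ and the double cover of $\Gamma$ given by local orientations of $S$.

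\subsection{Trapezoids}

The dual complex of the picture has a vertex for each face and a unit square for each crossing. It lies in $S$, and its complement is a collar of $\partial S$. Edges dual to $\alpha$-sides are \emph{horizontal}, and edges dual to $\beta$-sides are \emph{vertical}. The labels define maps $g_1,g_2$ to $\Gamma$, which depend on the horizontal and vertical coordinates respectively.

The two squares at a lens share two edges. Remove their halves containing the lens vertex, and identify the two exposed diagonals to one \emph{crease edge}. We obtain a homeomorphic complex $X$, with maps $g_1,g_2:X\to\Gamma$ that agree on crease edges. No remaining horizontal or vertical edge is dual to a fold.

The complex $X$ is flat at regular vertices. At a hexagon vertex, the two crease edges continue each other in a straight line. They form \emph{creases}, which join exceptional vertices and spell reduced words. By Proposition \ref{prop:tight}(4) and (5), there are boundedly many creases.

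Extend each vertical edge at an exceptional vertex until it reaches a crease or an exceptional vertex. Cut $X$ along these segments, the creases and the boundary edges. Each piece $Z$ is a Euclidean \emph{trapezoid} with two vertical sides, one of which may be a point. To see this, take a vertical segment across $Z$; it is finite because the $\alpha_e$ are arcs. Slide it sideways. Since no crease is closed, it eventually shrinks to a point or meets a vertical cut, and in the latter case it lies entirely in the cuts.

The other two sides of $Z$ lie in creases, or are horizontal edges. Thus $Z$ lies in a rectangle on which $g_1$ spells a word $h_Z$ horizontally and $g_2$ spells a word $u_Z$ vertically. The word $h_Z$ is an edge or a factor of a crease word.

Admissibility gives a homotopy from $\phi g_1$ to $g_2$. Its reduced track at a vertex $p$ is the \emph{tether} $w_p$. Tethers at boundary vertices are bounded. If a path from $p$ to $q$ has images $h$ and $u$ under $g_1$ and $g_2$, then
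\begin{equation}\label{eq:tether}
[\phi(h)\,w_q]=[w_p\,u].
\end{equation}
Along a vertical segment, $|w_p|$ first decreases and then increases, with slope $\pm1$. Subdivide the vertical cuts at these minima. The cuts now form a graph of bounded size, whose vertices we call \emph{nodes} and whose edges we call \emph{seams}. All exceptional vertices are nodes.

\subsection{Tethers}

Two nodes are \emph{neighbours} if they lie on a common trapezoid or seam. We understand this in the universal cover, so that each pair comes with a connecting path. Let $\mathcal V$ be the set of $g_1$-words of these paths. It has bounded size, and its members are edges, trivial words or factors of crease words.

A word is \emph{constructed} from a set $\mathcal X$ if it is obtained from members of $\mathcal X$ and edges by boundedly many operations of taking factors, inverses, reduced products and reduced powers. The exponents are not restricted.

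\begin{lem}\label{lem:tether}
The tethers at nodes are constructed from $[\phi(\mathcal V)]$.
\end{lem}

\begin{proof}
Lift the tethers to geodesics $w_p=[a_p,b_p]$ in $T$, where $a_p=\phi g_1(p)$ and $b_p=g_2(p)$. On each tether we maintain, equivariantly, a \emph{frontier}, up to which the tether has been constructed. At a boundary node we start with the frontier $b_p$. At any other node we start with the farthest point of $w_p$ that lies on $[a_p,a_q]$ for some neighbour $q$.

For neighbours $p,q$, let $I_{pq}$ be the segment formed by the edges that separate $\{a_p,a_q\}$ from $\{b_p,b_q\}$. It lies on both tethers and, if nonempty, starts at or before both frontiers. Call the pair \emph{finished} if $I_{pq}$ is empty or both frontiers have reached its end. By \emph{copying} a factor, we may advance the frontier of $p$ along $I_{pq}$ as far as that of $q$.

If one frontier of an unfinished pair has reached the end of $I_{pq}$, copying finishes the pair. Otherwise each unfinished pair has a signed distance between its frontiers. Consider a component of the finite graph of unfinished pairs.

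Suppose first that these distances sum to zero around every cycle. Copy outward from the most advanced frontier. This finishes a pair, or makes all the distances in the component zero.

Suppose instead that some simple cycle has nonzero sum. Copy around it repeatedly, in the direction of gain, until a pair is finished. From the third round on, each step appends the word appended in the preceding step. So the whole procedure takes boundedly many products, powers and factors.

There are boundedly many pairs. After boundedly many operations, therefore, the two frontiers of every unfinished pair coincide.

Suppose that some frontier is not yet at $b_p$. Let $y$ be the next edge of $w_p$, and let $H$ be the open half-tree beyond its midpoint. If $q$ is a neighbour with $b_q\in H$, then $y\subset I_{pq}$, so $y$ is also the next edge of $w_q$. Let $\mathcal P$ be the set of nodes reached from $p$ by such steps. It contains no boundary node. The distance from $y$ to $g_2(q)$, for $q\in\mathcal P$, is at most the length of the longest tether at a node.

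Let $\Omega$ be the part of $g_2^{-1}(H)$ lying in trapezoids or seams that have a node in $\mathcal P$. The map $g_2$ is geodesic on seams, so a seam that meets $\Omega$ has an end in $\mathcal P$. Hence $\Omega$ is a union of components of $g_2^{-1}(H)$. The image of a trapezoid is spanned by the images of its nodes, so the distance from $y$ attains a maximum on $g_2(\Omega)$. A region of the $\beta$-curves at this maximum has all its exits directed toward $y$, and it contains no boundary vertex. It is a peak, contrary to Proposition \ref{prop:tight}(1).
\end{proof}

The next result is what allows us to treat maps that are not injective on $\pi_1$.

\begin{prop}\label{prop:system}
There is a system of boundedly many words, with an attractor of bounded size, that contains all $h_Z$ and $u_Z$, the words on the seams, and the tethers at the nodes. It has a $\phi$-table in which every member of $\mathcal V$ is a first entry.
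\end{prop}

\begin{proof}
A factor of a concatenation is a concatenation of factors. A factor of $y^j$ consists of a power of $y$ and at most two factors of $y$. The root of a cyclically reduced word is one of its factors. By induction, any word constructed from words carried by $\Gamma_j$ therefore has an \emph{expression} of the following form. It is built from edges and carried words by boundedly many concatenations without cancellation and powers of primitive words.

If $x$ is carried by $\Gamma_j$, then $[\phi(x)]$ is carried by $\Gamma_{j+1}$, apart from bounded end segments. Applying $\phi$ to an expression shows that its image is constructed from words carried by $\Gamma_{j+1}$.

By Lemma \ref{lem:tether} and \eqref{eq:tether}, the $g_2$-words between neighbours are constructed from $[\phi(\mathcal V)]$. Since $g_1=g_2$ on creases, so are the members of $\mathcal V$. Induction on $j$ now shows that they have expressions in words carried by $\Gamma_n$. The subexpressions and their images form the $\phi$-table. Include in the system all words occurring in these constructions.

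It remains to find an attractor. The carried words in the expressions are factors of creases. After taking parallel copies, they are spelled by boundedly many disjoint simple arcs in $S$. We use the sparseness of simple arcs, in the spirit of \cite{BS}. These arcs cut the discs $D_v$ into rectangles between parallel segments, and other pieces with boundedly many sides in total. Mark the positions adjacent to those other pieces, including the ends. A factor with no mark can be slid to the next parallel strand on its left. Repeating this moves it monotonically along an arc $\alpha_e$, so it eventually reaches a mark.

Next consider the reduced images of the carried words. Mark the positions within a suitable bounded distance of the images of the marks. A factor away from the ends lies in the image of a factor $y$, beyond the reach of bounded cancellation and with bounded excess. A copy of $y$ through a mark gives a copy of that factor through a new mark.

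Every other word is constructed from those already treated. Factors and inverses need no new marks. For a reduced product, mark the junction. For a reduced power $pc^j\bar p$, mark the two ends of $c^j$ and the end of its first $c$.
\end{proof}

\subsection{Threads}

In a square dual to a diagonal crossing, join the two cell vertices by a \emph{diagonal edge}. A \emph{thread} is a maximal straight path of diagonal edges with no node in its interior. The maps $g_1$ and $g_2$ spell the same word along it. Its interior is embedded and disjoint from the creases. The clusters are the components of the graph formed by the cells, creases and threads. Closed threads without nodes have weight zero, and we ignore them.

The \emph{itinerary} of a thread lists its passages through vertical seams. Each \emph{symbol} records the seam, the side from which it is crossed, and whether the thread is rising or falling along it. Any line of slope $\pm1$ has an itinerary in the same sense. Let $\nu$ bound the numbers of symbols and nodes, and put $\Lambda=1+\max|\phi(e)|$.

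\begin{lem}\label{lem:facts}
\begin{enumerate}
\item The points of a seam whose lines begin with a given itinerary form an interval. If two thread segments have the same itinerary and start at distance $\delta$, they spell the same word, and this word is $\delta$-periodic.
\item Two passages of a thread through the same seam, separated by $\ell$ edges, are at distance at most $\Lambda\ell$.
\item Suppose that a thread segment spells a periodic word with primitive period of length $p$. Consider times $s$ at distance at least $4p$ from its ends. With at most $2\nu$ exceptions, a symbol occurs at time $s$ if and only if it occurs at time $s+2p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Trapezoids are convex. So two lines with the same itinerary bound an immersed flat parallelogram, on which $g_1$ depends only on the abscissa and $g_2$ only on the ordinate. Both assertions follow.

(2) By \eqref{eq:tether}, the tether length changes by at most $\Lambda$ along a diagonal edge. Along a vertical seam it is monotone with slope $\pm1$.

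(3) The thread crosses the same disc $D_v$ in parallel at times $s$ and $s+2p$. Let $Q_s$ be the rectangle between these two strands. A strand lying in $Q_s$ is trapped between them for at least one period in each direction. By primitivity, its time is congruent to $s$ modulo $p$. It cannot run in the opposite direction, since no nontrivial element of a free group is conjugate to its inverse.

The loop of length $2p$ preserves orientation. So the strands at times $s,s+2p,s+4p,\dots$ are monotonically ordered. Each node therefore lies in at most two rectangles $Q_s$. If $Q_s$ contains no node, a seam entering through one strand must leave through the other. The direction of crossing is the same, and so is the slope, again because the loop preserves orientation.
\end{proof}

\begin{prop}\label{prop:threads}
The itinerary of a thread is a product of boundedly many powers $\gamma^j$ of strings $\gamma$ of bounded length. When $j$ exceeds a bounded constant, the displacement along the seam during one passage of $\gamma$ is a bounded multiple of the primitive period of the word spelled.
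\end{prop}

\begin{proof}
Fix $t$ large in terms of $\Lambda$ and $\nu$.

\step{Step 1: every sufficiently long itinerary contains a $t$-th power.}
A \emph{stride} is a passage across a trapezoid; its length is the width of that trapezoid. We induct on the number of trapezoids used. Let $G$ strides suffice for fewer trapezoids, and let $\ell$ be the largest width used. We may assume that every $G$ consecutive strides use the widest trapezoid. So each stride has length at most $\ell$, and any $G$ consecutive strides have total length at least $\ell$.

Choose $m$ large in terms of $G,t,\Lambda,\nu$, and consider $m'$ strides, with $m'$ much larger than $\nu^{m+1}$. Some symbol occurs at least $m'/\nu$ times. By Lemma \ref{lem:facts}(2), these passages lie in an interval of length at most $\Lambda m'\ell$. Sort them along the seam. At least half of the gaps have length at most $4\Lambda\nu\ell$. By Lemma \ref{lem:facts}(1), the string of the next $m$ symbols changes across at most $\nu^m$ gaps, apart from those involving the last $m$ passages.

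Hence two segments of $m$ strides have the same itinerary and are at distance at most $4\Lambda\nu\ell$. Their word has length at least $\lfloor m/G\rfloor\ell$ and primitive period $p\leq4\Lambda\nu\ell$. By Lemma \ref{lem:facts}(3), the passages repeat with period $2p$ on a stretch longer than $\ell+2(t+1)p$. Every stretch of length $\ell$ contains a passage, so we obtain a $t$-th power. All the bounds used are computable.

\step{Step 2: for each bounded string $\gamma$, a thread contains boundedly many maximal powers $\gamma^j$ with $j\geq t$.}
Let $\ell_\gamma$ be the total length of the strides in $\gamma$. Let $p$ be the primitive period of the word spelled. By Lemma \ref{lem:facts}(3) and the choice of $t$, a passage occurs in every $2p$ edges throughout some copy of $\gamma$. So $\ell_\gamma/p$ is bounded.

The lines that follow $\gamma$ and return to its first symbol start in an interval $J$. Their return map is a translation by some $\delta$. Here $\delta\neq0$ because the thread is not closed, and $|\delta|\leq\Lambda\ell_\gamma$ by Lemma \ref{lem:facts}(2). By Lemma \ref{lem:facts}(1) and the Fine--Wilf lemma, two thread segments with itinerary $\gamma^{t-1}$ that start at distance at most $|\delta|$ are separated by a multiple of $p$. In particular, $\delta$ is a bounded multiple of $p$.

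A maximal power that is not near the beginning of the itinerary starts in $J\setminus(J+\delta)$, an interval of length at most $|\delta|$. There are at most $1+|\delta|/p$ such starting points. This proves Step 2.

By Step 1, these boundedly many maximal powers leave gaps of bounded length. The proposition follows.
\end{proof}

\section{Proofs of Theorems}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:bounded}}]
Take a tight picture. Its cost is $k=\MF[f]$, which is bounded by the cost of the picture of $(\mathrm{id},f)$. Let $W$ be the system of Proposition \ref{prop:system}. Orient each trapezoid $Z$, and lift $h_Z$ to the orientation cover accordingly. A vertex of $Z$ is a pair of positions, one in $h_Z$ and one in $u_Z$. Name the coordinates of the nodes.

The following are defined in $M(W)$ by formulas of bounded size: the slanted sides of the trapezoids, the identifications along seams, and the segments of threads within a trapezoid. Indeed, each is an equality of factors. So the labelled, oriented link of a vertex is definable too, and hence its weight.

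We next define the passage of a thread through a power $\gamma^j$. Use the notation of Proposition \ref{prop:threads}, and let $x,x''$ be points of the first seam. Consider the condition:
\begin{itemize}
\item[$(*)$] Thread segments starting at $x$ and at $x''$ both follow $\gamma$ and return to its first symbol. The point $x''$ lies on the same side of $x$ as $x+\delta$. The seam word from $x$ to $x''$ is a positive power of the seam word from $x$ to $x+\delta$.
\end{itemize}
This condition forces the thread through $x$ to reach $x''$. To see this, develop the parallelogram between the two segments. Let $h$ be their common word, and let $y^j$, with $|y|=|\delta|$, be the seam word read in the direction in which the segments rise. The vertical word of the parallelogram is $y^jh$, and it begins with $h$. It is therefore a prefix of $y^\infty$. So all intermediate lines at multiples of $\delta$ are thread segments, and the return map joins them.

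Conversely, a long power in the itinerary of a thread satisfies $(*)$, apart from its last copy of $\gamma$. By Proposition \ref{prop:threads}, the word $y$ is then the $d$-th power of a primitive word, with $d$ bounded. A word is a power of such a $y$ exactly when it commutes with $y$ and is a $d$-th power, and this is first-order. Proposition \ref{prop:threads} thus gives a formula of bounded size that follows every thread of $X$ from end to end. By the preceding paragraph, whatever this formula follows is a thread, also in any other complex assembled from the same pattern of trapezoids.

A cluster without nodes is a single cell or a single thread. There are boundedly many other clusters, and each has boundedly many nodes and thread ends. By Lemma \ref{lem:weight}, only nodes, thread ends and isolated cells contribute to indices. Hence one sentence of bounded size, true in $M(W)$, asserts that coordinates of the nodes exist with the following properties.
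\begin{enumerate}
\item They have the given order, and the words and orientations agree along the seams.
\item The boundary words and boundary tethers are the given ones, and \eqref{eq:tether} holds for every seam, with $[\phi(h)]$ read from the table.
\item The links at the nodes are the given ones, and all other vertices are regular.
\item The formula above follows every thread from end to end, and exactly $k$ clusters have nonzero total weight.
\end{enumerate}

Theorem \ref{thm:words} gives a system of bounded length that satisfies this sentence and has the corresponding $\phi$-table. By (1), its trapezoids assemble into a complex homeomorphic to $X$, piece by piece. Restore the half-squares along its creases, attach the boundary collar, and dualize. We obtain two labelled families of curves on $S$, with boundedly many crossings and with disc faces.

By (2), the new tethers define a homotopy from $\phi g_1$ to $g_2$ on the seams, with the prescribed boundary values. It extends over the trapezoids because $\Gamma$ is aspherical. So the curves form a picture. By (3), (4) and Lemma \ref{lem:weight}, its cost is $k$. No picture has smaller cost, by Proposition \ref{prop:cost}.
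\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:closed}}]
\step{Step 1: a convex factorization.}
Let $H=f_*(\pi_1S)$. A proper subgroup of finite index in $\pi_1S$ needs more generators than $\pi_1S$, and $\pi_1S$ is Hopfian. So $H$ has infinite index and is free, say of rank $\rho$. The group $H^1(H;\Z/2)$ injects into $H^1(S;\Z/2)$ with vanishing cup products. Hence $2\rho\leq2-\chi(S)$.

Give $S$ a hyperbolic metric. The convex core of the cover belonging to $H$ has area
$$2\pi\max\{\rho-1,0\}\leq-\pi\chi(S),$$
at most half the area of $S$. If $H$ is trivial, use a point in place of the core. A small convex polygonal neighbourhood $Y$ of the core therefore does not map onto $S$. Triangulating geodesically, we obtain the following data.
\begin{itemize}
\item A simplicial triangulation of $S$ with positive angles, summing to less than $\pi$ in each triangle and to $2\pi$ at each vertex.
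\item A simplicial immersion $p:Y\to S$ of a compact connected surface. It misses the interior of some triangle, and its boundary angles are at most $\pi$.
\item A piecewise linear map $h:S\to Y^\circ=\operatorname{int}Y$ with $ph\simeq f$.
\end{itemize}
We use nothing else about these data. They can be found by enumeration, since the existence of the angles is a linear feasibility problem and a homotopy can be found by search.

Let $k=\MF[f]$. The projection $S\times S\to S$ to the second factor is locally trivial as a pair with the diagonal. So we can lift a homotopy from a minimal map to $ph$ without changing the coincidence set, as in Brooks's theorem \cite{Br}. This gives a map
$$(f_1,f_2):S\to S\times Y^\circ,\qquad f_1\simeq\mathrm{id},\quad f_2\simeq h,$$
with at most $k$ points sent to $\Delta=\{(p(y),y)\}$.

Isotopies of $S$ that preserve every simplex lift to $Y$. Applying them to both coordinates preserves the coincidence set, even if they vary with the point of the domain. We may therefore assume that $f_1$ is transverse to the dual graph of the triangulation, with no coincidences over that graph. Among all such pairs, minimize first the number of preimages of triangle centres, and then the number of circles in the preimage of the dual graph.

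\step{Step 2: the link condition.}
Let $R$ be a component of the preimage of the closed dual cell at a vertex $v$. Each corner of $R$ lies over the centre of a triangle; give it the angle of that triangle at $v$. Let $\theta(R)$ be the sum of these angles. We claim that $\theta(R)\geq2\pi$ if $R$ is a disc.

Suppose not. Then $\partial R$ has degree zero around the dual cell. It passes every centre that it visits at least twice, so the visited triangles have total angle less than $\pi$. Identify the open star of $v$ with the plane, so that triangles are linear cones with the given angles and the dual cell is the unit disc. We are free to place the two adjacent unvisited centres very near the visited cones, or near their common edge if no centre is visited. Then $f_1(\partial R)$ lies in the open arc $A$ between these two centres, which has angle less than $\pi$.

Let $O$ be the open disc of radius $2$, and let $O_A$ be its open sector over $A$. Both are convex. For $y\in p^{-1}(v)$, the open star of $y$ maps onto a convex cone $K_y$. Cut $Y^\circ$ along the circles and arcs of radius $3$ about these points. For $O'=O$ or $O_A$, the piece of $(O'\times Y^\circ)\setminus\Delta$ at $y$ is a convex set with an affine plane removed. It has the homotopy type of a meridian circle if $O'$ meets $\operatorname{int}K_y$, and is contractible otherwise. The second case can occur only for $y\in\partial Y$, where the piece is attached along a contractible set.

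By van Kampen's theorem, $\pi_1((O\times Y^\circ)\setminus\Delta)$ is the free product of $\pi_1((O_A\times Y^\circ)\setminus\Delta)$ and a free group generated by some meridians. Kill these meridians. This is a retraction that sends every meridian to a conjugate of a meridian or to $1$.

If $R$ contains $k_R$ coincidences, its boundary loop is a product of $k_R$ conjugates of powers of meridians. Apply the retraction, and cone off each remaining power. This refills $R$ in $O_A\times Y^\circ$ with at most $k_R$ coincidences. The homotopy class is unchanged, since $S\times Y$ is aspherical.

Now apply radial isotopies to both coordinates. First move $f_1(R)$ into $A$, and then push it slightly outside the dual cell. If $R$ has corners, this removes preimages of centres, and transversality can be restored without creating new ones. If it has none, this removes a circle. Both contradict minimality, which proves the claim.

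\step{Step 3: counting area.}
We finish with the familiar area argument for degree one maps of surfaces. For a triangle $\tau$, let $a_\tau>0$ be $\pi$ minus its angle sum, and let $m_\tau$ be the number of preimages of its centre. Euler's formula and Step 2 give
$$2\pi\chi(S)=\sum_R\bigl(2\pi\chi(R)-\theta(R)\bigr)-\sum_\tau m_\tau a_\tau\leq-\sum_\tau m_\tau a_\tau.$$
On the other hand, $\sum a_\tau=-2\pi\chi(S)$, and $m_\tau\geq1$ because $f_1$ is surjective. So $m_\tau=1$ for every $\tau$.

Let $D$ be a small disc about the centre of a triangle missed by $p$. Then $f_1$ maps $f_1^{-1}(D)$ homeomorphically onto $D$. Remove these two discs, and identify the remaining domain with $S_0$ so that $f_1$ is the identity on the boundary. Put $f'=ph$. Since $f_2\simeq hf_1$ in $Y$, we have $pf_2\simeq f'f_1$ in $S_0$. Proposition \ref{prop:cost} gives $\MF[f'|_{S_0}]\leq k$. This number does not depend on the size of $D$.

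Conversely, a selfmap of $S_0$ homotopic to $f'|_{S_0}$ is null-homotopic on $\partial S_0$. It extends over $D$ with image in $S_0$. The extension is homotopic to $f$, has no additional fixed points, and is not surjective.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Suppose that $\partial S\neq\emptyset$. Up to homeomorphism fixing $\partial S$, there are finitely many labelled curve configurations with the prescribed boundary, disc faces and at most $N$ crossings. Whether one of them is a picture is decided by comparing reduced paths in $\Gamma$. Its cost is computed by Lemma \ref{lem:weight}. Theorem \ref{thm:bounded} then gives $\MF[f]$.

Suppose that $S$ is closed. Search in parallel for an inverse of $f_*$ and for the data in Step 1 of the preceding proof. One of the searches terminates. In the second case, Theorem \ref{thm:closed} reduces the problem to a surface with boundary.

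In the first case, $f$ is homotopic to a homeomorphism, so $\MF[f]=N(f)$ by Theorem \ref{thm:JG}. Take a piecewise linear representative with finitely many fixed points, and compute their indices. Whether two of them lie in the same class is an instance of the twisted conjugacy problem for an automorphism of a closed surface group. This problem is solvable \cite{BMV}, so $N(f)$ is computable.
\end{proof}

\section{Examples}\label{sec:examples}

The first example shows why clusters must replace fixed point classes.

\begin{exam}
Let $S$ be the pair of pants, and let $f$ be Jiang's map \cite{J84}, which induces $a\mapsto a^{-1}$, $b\mapsto a^{-1}b^2$. All its fixed point classes have index zero. For the class of the base point, the last example of \cite{ZZ1} explains this by a trivial fixed subgroup and one attracting fixed word. Nevertheless, Jiang proved that $\MF[f]>0$. By Proposition \ref{prop:cost}, every picture of $f$ has a cluster of nonzero index. Its index is cancelled within the fixed point class only by other clusters.
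\end{exam}

The second example shows why divisibility enters the proof of Lemma \ref{lem:exponent}.

\begin{exam}
On a subdivided rose with petals $a$ and $b$, let $\phi$ fix $a$ and collapse $b$. The word $(a^db)^j$ has an expression of size independent of $d$ and $j$, and its reduced image is $a^{dj}$. Thus a $\phi$-table can multiply two unbounded exponents, and linear arithmetic does not suffice. However, the multiplier $d$ depends only on the period $a^db$. This is the property that turns the products into divisibility conditions.
\end{exam}

\end{document}
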